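\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}

\begin{document}
\title[Elephants and obstructions]{Elephants and obstructions: K3 sections of Fano threefolds of nonnegative genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alt{\i}nok, Brown and Reid conjectured that a Fano threefold with terminal singularities, together with an anticanonical divisor, deforms to an orbifold containing a quasismooth K3 surface. We prove this whenever the anticanonical system has no fixed component. This includes every Fano threefold of the Mori category with $h^0(-K)\geq 2$.
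\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to remove, by deformation, the non-isolated singularities of anticanonical divisors on Fano threefolds. A \emph{$\Q$-Fano threefold} is a complex projective threefold $X$ with terminal singularities and $-K_X$ ample. We call it \emph{Mori--Fano} if it is also $\Q$-factorial of Picard number one. Its \emph{genus} is $h^0(-K_X)-2$, and a member $D$ of $|-K_X|$ is an \emph{elephant}. The pair $(X,D)$ is \emph{quasismooth} if $X\setminus D$ is smooth and, at each point of $D$, the pair is analytically isomorphic to
\begin{equation*}
\{x=0\}/\bmu_r\ \subseteq\ \C^3/\bmu_r(1,a,-a),\qquad r\geq 1,\quad \gcd(a,r)=1.
\end{equation*}
In that case $D$ is a K3 surface with Du Val singularities. Alt{\i}nok, Brown and Reid \cite[4.8.3]{ABR} conjectured that every $\Q$-Fano threefold deforms to one with only quotient singularities, and that every pair $(X,D)$ deforms to a quasismooth pair. (We follow the formulation in \cite{S3}.)

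Our argument rests on the following observation.

\begin{quote}
On the generic member of a complete family, a curve along which all elephants are singular has to follow every deformation of the threefold. But one such curve has a nonzero obstruction space, and Hodge theory on the threefold shows that each element of this space is the obstruction attached to some deformation.
\end{quote}

Two facts make this work. Suppose that $X$ has quotient singularities and that $|-K_X|$ is \emph{mobile}, that is, nonempty and without fixed component.

\begin{enumerate}
\item If all elephants are singular along a curve $C$, then $H^2(T_X(-\log C))=0$.
\item If there is such a curve, then there is a rational one on which the local sections of $\cO_X(-K_X)$ generate a line bundle of degree $-1$. Since $X$ is terminal, the expected dimension of the deformation space of this curve is negative.
\end{enumerate}

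Many cases of the conjecture are known. For Gorenstein $X$ the general elephant is Du Val (\cite{Sh}, \cite{R1}) and $X$ is smoothable \cite{Na}. For non-Gorenstein $X$ there are partial results in \cite{Mi} and \cite{T1}, and a birational approach in \cite{Al}. The closest work, and to our knowledge the strongest, is that of Sano (\cite{S1}, \cite{S2}, \cite{S3}). He proved that deformations of $X$ are unobstructed, that all non-quotient singularities except one, called $A_{1,2}/4$, can be deformed away, and that the conjecture holds if some elephant has \emph{isolated} singularities. We use all three theorems. What we add is the treatment of elephants that are singular along curves. There are two main results.

\begin{quotation}
Arbitrary Picard number (Theorem \ref{main}): If $X$ is a $\Q$-Fano threefold and $|-K_X|$ is mobile, then $(X,D)$ deforms to a quasismooth pair for every elephant $D$.

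Picard number one (Theorem \ref{prime} and Corollary \ref{mori}): If a Mori--Fano threefold has an elephant, then its general elephant is reduced and irreducible. Consequently both parts of the conjecture hold for all Mori--Fano threefolds of genus at least $0$.
\end{quotation}

\noindent Of the $39{,}550$ candidate Hilbert series of Mori--Fano threefolds, $34{,}759$ have genus at least $0$ \cite[Table 1]{BKR}. In this range it follows that the basket of singularities must fit on a K3 surface (Corollary \ref{rank}). It also follows that the bound $h^0(-K_X)\leq 10$ of Takagi \cite{T2} and Sano \cite{S1} for primary non-Gorenstein threefolds holds with no hypothesis on elephants (Corollary \ref{takagi}).

We do not settle the conjecture in genus $-1$ or $-2$, nor for those $X$ which are not Mori--Fano and whose anticanonical system has a fixed component. Nor do we assert that $X$ has a Du Val elephant before it is deformed.

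Hodge theory enters through one identification. Resolve the base ideal of $|-K_X|$ on a smooth model $\fW$, with fixed part $F$, free part $M$ and $B=F_{\rm red}$. Then
\begin{equation}\label{key}
T_{\fW}(-\log B)\,(K_{\fW/X}-F+B)\ \cong\ \Omega^2_{\fW}(\log B)\otimes M .
\end{equation}
The right side has no $H^2$, by the Akizuki--Nakano theorem. The left side consists of vector fields which are tangent to every curve of multiple base points. The idea of producing non-equisingular deformations from the vanishing of such an $H^2$ comes from \cite{NS} and \cite{Na}, and is also the basis of Sano's work. The curve in (2) is found by the concentration method of Kawamata and Shokurov (compare \cite{R1}).

The exposition falls into three parts. Part \ref{part1} concerns a single threefold and draws the consequences of the vanishing theorems. Part \ref{part2} constructs the obstruction space of a curve and proves the main results. Part \ref{part3} supplies two standard tools in the form we need, namely vanishing on orbifolds and the existence of a complete family.

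Conventions: $T_X$ is the sheaf of derivations of $\cO_X$. For an irreducible curve $C\subseteq X$, we write $T_X(-\log C)$ for the subsheaf of those which are tangent to $C$ at its generic point. If $n:\tilde C\to X$ is the normalization of $C$, we put
\begin{equation*}
\mathcal N_C=n^*\cO_X(-K_X)/\text{torsion}.
\end{equation*}
Stacks are Deligne--Mumford. A $\Q$-line bundle on a stack is ample if a multiple descends to an ample bundle on the coarse space. Line bundles are often written additively, and $\lceil N-\Delta\rceil$ means $N-\lfloor\Delta\rfloor$.

\part{The anticanonical base locus\label{part1}}

\section{The covering stack and its resolution\label{setup}}

An \emph{$A_{1,2}/4$ point} is a singularity analytically isomorphic to
\begin{equation*}
V/\bmu_4(1,3,2,1),\qquad V=\{x^2+y^2+z^3+u^2=0\}\subseteq\C^4 .
\end{equation*}
Throughout Part \ref{part1}, $X$ is a $\Q$-Fano threefold such that $|-K_X|$ is mobile and each singular point is a cyclic quotient or an $A_{1,2}/4$ point.

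Let $\kappa:\fX\to X$ be the stack whose charts are the local index-one covers, and let $L=\omega_{\fX}^{-1}$. This is an ample line bundle, the functor $\kappa_*$ is exact, and
\begin{equation*}
\kappa_*L=\cO_X(-K_X),\qquad \kappa_*T_{\fX}=T_X .
\end{equation*}
Let $\fb\subseteq\cO_{\fX}$ be the base ideal of $H^0(L)$. Its zero set has dimension at most one.

Give $x,y,z,u$ the degrees $3,3,2,3$, so that the equation of $V$ is homogeneous of degree $6$. The stack-theoretic weighted blow-up
\begin{equation*}
V_1=\left[\big((V\setminus 0)\times\mathbb A^1\big)/\mathbb G_m\right]\longrightarrow V
\end{equation*}
is smooth and $\bmu_4$-equivariant. By Artin approximation, $\fX$ and $[V/\bmu_4]$ are \'etale locally isomorphic at each $A_{1,2}/4$ point. Performing this blow-up at all of these points gives $\nu:\fX_1\to\fX$ with $\fX_1$ smooth. If $E$ is the exceptional divisor, then
\begin{equation}\label{wt}
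K_{\fX_1/\fX}=4E,\qquad \fb\,\cO_{\fX_1}\subseteq\cO(-3E).
\end{equation}
The first formula is adjunction, since $11-6-1=4$. For the second, a generator of $\omega_V$ has odd $\bmu_4$-weight. So every monomial in an invariant local section of $L$ involves $x$, $y$ or $u$.

Next choose a sequence $\rho:\fW\to\fX_1$ of blow-ups with smooth centers lying over the zero set of $\fb$, such that
\begin{equation*}
\fb\,\cO_{\fW}=\cO(-F),\qquad F=\sum f_iB_i,\quad f_i\geq 1,
\end{equation*}
and $B=\sum B_i$ has simple normal crossings. Put $\mu=\nu\rho$ and $\bar\mu=\kappa\mu$, and write
\begin{equation*}
K_{\fW/\fX}=\sum k_iB_i,\qquad M=\mu^*L-F .
\end{equation*}
The bundle $M$ is globally generated. All $B_i$ are exceptional, and $\mu$ is an isomorphism outside $B$. Since $\mu$ is a composition of blow-ups, there is a $\Q$-divisor
\begin{equation}\label{P}
P=\sum p_iB_i,\quad 0<p_i<1,\qquad\text{with }\mu^*L-P\text{ ample}.
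\end{equation}
We call $B_i$ \emph{horizontal} if its image in $X$ is a curve, and \emph{vertical} if its image is a point. Accordingly $B=B_h+B_v$.

\section{The basic vanishing}

Define
\begin{equation*}
J=K_{\fW/\fX}-F+B,\qquad \mathcal G=T_{\fW}(-\log B)(J),\qquad \mathcal K=R\bar\mu_*\mathcal G .
\end{equation*}
Since $\cO(J)=\omega_{\fW}(B)\otimes M$, contraction with logarithmic $3$-forms gives the isomorphism $\mathcal G\cong\Omega^2_{\fW}(\log B)\otimes M$ of (\ref{key}).

\begin{lemma}\label{basic}
i) $H^q(\fW,\mathcal G)=0$ and $R^q\bar\mu_*\mathcal G=0$ for $q\geq 2$.

ii) Let $\mathcal T$ be a coherent sheaf on $X$. Suppose there is a morphism $\mathcal K\to\mathcal T$ in the derived category which is an isomorphism outside a closed set of dimension at most one. Then $H^2(X,\mathcal T)=0$.
\end{lemma}

\begin{proof}
i) For small rational $\delta>0$ the class
\begin{equation*}
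M+\delta(F-P)=(1-\delta)M+\delta(\mu^*L-P)
\end{equation*}
is ample, and the coefficients of $\delta(F-P)$ lie in $(0,1)$. So Lemma \ref{AN} gives $H^q(\mathcal G)=0$ for $q\geq2$. It applies equally after twisting by the pull-back of any ample line bundle on $X$. The Leray spectral sequence and Serre vanishing then give $R^q\bar\mu_*\mathcal G=0$.

ii) By i), the cone $Q$ of $\mathcal K\to\mathcal T$ has cohomology sheaves only in degrees $\leq 0$. They are supported in dimension at most one, so $\mathbb H^2(Q)=0$. Also $\mathbb H^2(\mathcal K)=H^2(\mathcal G)=0$.
\end{proof}

\section{The points of type $A_{1,2}/4$}

\begin{proposition}\label{H2}
$H^2(X,T_X)=0$.
\end{proposition}

\begin{proof}
Write $\rho^*E=\sum e_iB_i$. By (\ref{wt}) we have $f_i\geq 3e_i$. Since also $f_i\geq1$, this gives $f_i-1\geq 2e_i$ for every $i$, and so
\begin{equation*}
J=K_{\fW/\fX_1}+4\rho^*E-(F-B)\leq K_{\fW/\fX_1}+2\rho^*E .
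\end{equation*}
Thus $d\rho$ maps $\mathcal G$ to $\rho^*\big(T_{\fX_1}(2E)\big)(K_{\fW/\fX_1})$. Now $R\rho_*\cO(K_{\fW/\fX_1})=\cO_{\fX_1}$. If $j:X^\circ\to X$ is the inclusion of the smooth locus, we obtain morphisms
\begin{equation}\label{toj}
\mathcal K\longrightarrow R(\kappa\nu)_*T_{\fX_1}(2E)\longrightarrow Rj_*T_{X^\circ}.
\end{equation}
We claim that the second arrow is zero on $\mathcal H^1$.

At a quotient point $R^1j_*T_{X^\circ}=0$, because $H^1(\C^3\setminus0,\cO)=0$. At an $A_{1,2}/4$ point the map in question is the $\bmu_4$-invariant part of the graded map
\begin{equation}\label{graded}
H^1(V_1,T_{V_1}(2E))\longrightarrow H^1(V\setminus0,T_V).
\end{equation}
The normal bundle sequence of $V\setminus 0$ in $\C^4$ and the vanishing of $H^1(V\setminus0,\cO)$ identify the target with the Jacobian ring $\C[z]/(z^2)$, with degrees lowered by $6$. So the target lies in degrees $-6$ and $-4$. Compute the source by the \v Cech complex of the cover given by the four coordinates. A local section of $T_{V_1}(-\log E)$ is a sum of homogeneous vector fields of degree $\geq0$, and
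\begin{equation*}
T_{V_1}(2E)\subseteq T_{V_1}(-\log E)(3E).
\end{equation*}
So the source lies in degrees $\geq-3$, and (\ref{graded}) is zero.

By Lemma \ref{basic}i), $\mathcal K$ has no cohomology in degrees above $1$. A morphism from $\mathcal K$ to $\tau_{\geq1}Rj_*T_{X^\circ}$ is therefore determined by its effect on $\mathcal H^1$. By the claim, (\ref{toj}) lifts to a morphism $\mathcal K\to j_*T_{X^\circ}=T_X$. This is an isomorphism outside the base locus, and Lemma \ref{basic}ii) applies.
\end{proof}

\section{Vector fields along a multiple base curve}

For the rest of Part \ref{part1}, assume that $X$ has only quotient singularities. Then $\fX=\fX_1$ is smooth.

\begin{definition}
An irreducible curve $C\subseteq X$ is a \emph{multiple base curve} if every elephant is singular along $C$. Equivalently, $\fb\subseteq I_C^2$ at the generic point of $C$.
\end{definition}

Over the generic point of such a curve, $\mu$ factors through the blow-up of $C$. So there is a component $B_i$ dominating $C$ with
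\begin{equation}\label{double}
k_i=1,\qquad f_i\geq2 .
\end{equation}

Let $f:\mathcal C\to\fX$ be the normalization of the union of all curves in the zero set of $\fb$. We arrange that $\mu$ has two further properties.

\begin{enumerate}
\item[(a)] The map $B_h\to\fX$ factors as $f\circ h$ with $h:B_h\to\mathcal C$.
\item[(b)] The ideal $\mathfrak m$ of the finite set $\mu(B_v)$ pulls back to an invertible ideal $\cO(-Z)$. Thus $Z_{\rm red}=B_v$.
\end{enumerate}

\noindent For (a), begin the resolution by blowing up points until the strict transform of the union of the base curves is smooth. For (b), end it with blow-ups over the set $\mu(B_v)$.

\begin{proposition}\label{logC}
If $C$ is a multiple base curve, then
\begin{equation*}
H^2(X,T_X(-\log C))=0 .
\end{equation*}
\end{proposition}

\begin{proof}
Put
\begin{equation*}
J''=K_{\fW/\fX}-F,\qquad J'=J''+B_h=J-B_v .
\end{equation*}
For $0<\delta\ll\delta'\ll1$ we have $J'=K_{\fW/\fX}-\lfloor(1-\delta)F+\delta'Z\rfloor$. Hence
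\begin{equation*}
\mathcal J''=\mu_*\cO(J''),\qquad \mathcal J'=\mu_*\cO(J')
\end{equation*}
are the multiplier ideals of $\fb$ and of $\fb^{1-\delta}\mathfrak m^{\delta'}$. The higher direct images of $\cO(J'')$ and $\cO(J')$ are zero, by the local vanishing theorem \cite[\S9.4]{La} applied in \'etale charts. Let $\mathcal F=h_*\cO_{B_h}(J')$. Since $f$ is finite, it follows that
\begin{equation*}
f_*\mathcal F=\mathcal J'/\mathcal J'',\qquad R^qh_*\cO_{B_h}(J')=0\quad(q>0).
\end{equation*}

Let $N$ be the quotient of $f^*T_{\fX}$ by the saturation of $T_{\mathcal C}$. It is a vector bundle of rank two on $\mathcal C$. Consider the natural surjection
\begin{equation*}
\phi:(\mu^*T_{\fX})(J')\longrightarrow h^*N\otimes\cO_{B_h}(J').
\end{equation*}
By the projection formula, $R\mu_*\phi$ is the map of sheaves
\begin{equation*}
T_{\fX}\otimes\mathcal J'\longrightarrow f_*(f^*T_{\fX}\otimes\mathcal F)\longrightarrow f_*(N\otimes\mathcal F),
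\end{equation*}
and both arrows are surjective. So $R\mu_*\ker\phi$ is a sheaf, namely the kernel $\mathcal T'\subseteq T_{\fX}$ of this composition.

We claim that $d\mu:\mathcal G\to(\mu^*T_{\fX})(J)$ takes values in $\ker\phi$. A vector tangent to a vertical divisor is killed by $d\mu$, so the image lies in $(\mu^*T_{\fX})(J')$. The target of $\phi$ is locally free on the reduced divisor $B_h$, so $\phi\circ d\mu=0$ may be checked at the generic points of $B_h$. There it holds because $d\mu$ carries a vector tangent to $B_i$ to a vector tangent to the curve $\mu(B_i)$. This proves the claim and gives a morphism
\begin{equation*}
\mathcal K\longrightarrow\kappa_*\mathcal T'
\end{equation*}
which is an isomorphism outside the base locus.

Finally we check that $\kappa_*\mathcal T'\subseteq T_X(-\log C)$. Work at the generic point of $C$. There $\mathcal J''\subseteq I_C$ by (\ref{double}). If $\mathcal J'\subseteq I_C$, then the sections of $\mathcal T'$ vanish along $C$. Otherwise $\mathcal J'=\cO$ and the class of $1$ in $\mathcal F$ is nonzero. In that case a section of $\mathcal T'$ has zero image in $N$, so it is tangent to $C$. The proposition now follows from Lemma \ref{basic}ii).
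\end{proof}

\section{The first multiple base curve}

\begin{proposition}\label{first}
If $X$ has a multiple base curve, then it has a multiple base curve $C$ with
\begin{equation*}
\tilde C\cong\mathbb P^1,\qquad \deg\mathcal N_C=-1 .
\end{equation*}
\end{proposition}

\begin{proof}
Let
\begin{equation*}
\gamma=\min\left\{\frac{k_i+1-p_i}{f_i}:\ B_i\text{ horizontal}\right\}.
\end{equation*}
By (\ref{double}), $0<\gamma<1$. After a small perturbation of $P$ in (\ref{P}), the minimum is attained by a single component $G=B_{i_0}$. Let $C=\bar\mu(G)$. Since $k_{i_0}+1-p_{i_0}<f_{i_0}$, we have $f_{i_0}>k_{i_0}$. If some elephant $D$ were smooth at the generic point of $C$, then the pair $(X,D)$ would be canonical there, giving $f_{i_0}\leq\ord_GD\leq k_{i_0}$. So $C$ is a multiple base curve.

Put $\Delta=\gamma F+P$ and $J_1=K_{\fW/\fX}-\lfloor\Delta\rfloor$. The coefficient of $G$ in $J_1$ is $-1$, and the other horizontal coefficients are nonnegative. Also $\lfloor\Delta\rfloor\leq F$, so $J_1\geq-F$. The class
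\begin{equation*}
H=2\mu^*L-\Delta=(\mu^*L-P)+\gamma M+(1-\gamma)\mu^*L
\end{equation*}
is ample, and $\mu^*L+J_1=K_{\fW}+\lceil H\rceil$. Consider the sheaves
\begin{equation*}
\mathcal L_1=\bar\mu_*\cO(\mu^*L+J_1)\ \subseteq\ \mathcal L_0=\bar\mu_*\cO(\mu^*L+J_1+G)\ \subseteq\ \mathcal L=\cO_X(-K_X).
\end{equation*}
The quotient $\mathcal L/\mathcal L_0$ has finite support, and $\mathcal L_1=I_C\mathcal L$ at the generic point of $C$.

By Lemma \ref{AN}, $\cO(\mu^*L+J_1)$ has no higher cohomology. As in Lemma \ref{basic}, it has no higher direct images on $X$. Hence $H^1(\mathcal L_1)=0$. Since $J_1\geq-F$, we also have $H^0(\mathcal L_1)=H^0(\mathcal L)$. Therefore
\begin{equation}\label{nosec}
H^0(\mathcal L/\mathcal L_1)=0 .
\end{equation}

The map $G\to C$ factors through a map $\pi:G\to\tilde C$. The coefficient of $G$ in $\Delta$ is an integer, so adjunction and the vanishing of $R^1\bar\mu_*$ give
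\begin{equation*}
\mathcal L_0/\mathcal L_1=n_*\mathcal N,\qquad \mathcal N=\pi_*\cO_G\big(K_G+\lceil H|_G\rceil\big).
\end{equation*}
The sheaf $\mathcal N$ is torsion-free of rank one, so it is a line bundle. By (\ref{nosec}), $H^0(\mathcal N)=0$. By Lemma \ref{AN} on $G$ and the Leray spectral sequence,
\begin{equation*}
H^1(\tilde C,\mathcal N\otimes\eta)=0\qquad\text{for all }\eta\in\operatorname{Pic}^0\tilde C .
\end{equation*}
So $\chi(\mathcal N)=0$, that is, $\deg\mathcal N=g(\tilde C)-1$, and no line bundle of this degree has a nonzero section. This forces $g(\tilde C)=0$ and $\deg\mathcal N=-1$.

Finally, (\ref{nosec}) and $H^1(\mathcal N)=0$ give $H^0(\mathcal L/\mathcal L_0)=0$. As this sheaf has finite support, $\mathcal L_0=\mathcal L$. Thus $n^*\mathcal L\to\mathcal N$ is surjective, and $\mathcal N=\mathcal N_C$.
\end{proof}

\part{Elephants and obstructions\label{part2}}

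\section{The obstruction space of a curve\label{obs}}

In this section $k\supseteq\C$ is an algebraically closed field, $X$ is a projective threefold over $k$ with terminal cyclic quotient singularities, and $C\subseteq X$ is any irreducible curve. Let $S\subseteq\tilde C$ be the set of points lying over singular points of $X$. By a \emph{derivation} we mean a $\C$-linear derivation which carries $k$ into $k$. The $k$-linear derivations $\cO_{X,C}\to k(C)$ form the three-dimensional space $T_X\otimes k(C)$.

Fix $c\in S$, lying over $q\in X$. The index-one cover $(U',q')\to(X,q)$ is smooth and is \'etale outside $q'$. By the terminal lemma \cite[\S5]{R2}, it has $\bmu_r$-semi-invariant parameters
\begin{equation*}
x,\ y,\ z\qquad\text{of weights}\qquad 1,\ a,\ -a,
\end{equation*}
where $r>1$ and $\gcd(a,r)=1$. The germs of sections of $\cO_X(-K_X)$ at $q$ are the expressions $g\,\partial_x\wedge\partial_y\wedge\partial_z$ with $g\in\cO_{U',q'}$ of weight $1$.

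Choose a component $C'$ of the preimage of $C$ and a point of its normalization over $c$. This gives a valuation $\ord$ on $k(C')$. Take $g$ of weight $1$ whose restriction to $C'$ has the least possible order, which is finite. Replacing $x$ by $x+\lambda g$ for a general constant $\lambda$, we may assume
\begin{equation}\label{minx}
\ord x\leq\ord g\qquad\text{for all }g\in\cO_{U',q'}\text{ of weight }1 .
\end{equation}
Then $x\,\partial_x\wedge\partial_y\wedge\partial_z$ generates $\mathcal N_C$ at $c$. A derivation $\theta:\cO_{X,C}\to k(C)$ extends uniquely to a derivation $\cO_{U',C'}\to k(C')$, because the cover is \'etale at the generic point of $C'$.

\begin{definition}
A derivation $\theta:\cO_{X,C}\to k(C)$ is \emph{admissible} at $c\in S$ if
\begin{equation*}
\ord\theta(x)\geq\ord x,\qquad\ord\theta(y)>0,\qquad\ord\theta(z)>0 .
\end{equation*}
It is admissible at $c\in\tilde C\setminus S$ if it carries $\cO_{X,n(c)}$ into $\cO_{\tilde C,c}$.
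\end{definition}

Sums and differences of admissible derivations are admissible.

\begin{lemma}\label{adm}
Let $c\in\tilde C$.

i) A derivation $v$ of $\cO_{X,n(c)}$, followed by restriction to $C$, is admissible at $c$.

ii) Let $w$ be a derivation of $\cO_{\tilde C,c}$, preserving the maximal ideal if $c\in S$. Then restriction to $C$, followed by $w$, is admissible at $c$.
\end{lemma}

\begin{proof}
Only the case $c\in S$ needs proof.

i) The derivation $v$ extends uniquely to the function field of $U'$, and the extension commutes with $\bmu_r$. It preserves $\cO_{U',q'}$, because this ring is normal and the cover is \'etale in codimension one. So $v(x)$ is a regular function of weight $1$, and (\ref{minx}) applies to it. The functions $v(y)$ and $v(z)$ have nonzero weights, so they vanish at $q'$.

ii) The completed valuation ring of $\ord$ is $k[[t^{1/e}]]$ for some $e$, where $t$ is a parameter at $c$. On this ring $w$ is the sum of $w|_k$, acting on coefficients, and a regular multiple of $t\partial_t$. So $w$ does not decrease orders. It remains to note that $y$ and $z$ have positive order.
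\end{proof}

The $k$-linear admissible derivations form a lattice in $T_X\otimes k(C)$ at each point of $\tilde C$. So they define a vector bundle $\mathcal E$ of rank three on $\tilde C$, equal to $n^*T_X$ outside $S$. Let $\mathcal E'\subseteq\mathcal E$ be the line subbundle of those which are tangent to $C$, and put
\begin{equation*}
\mathcal R_C=\mathcal E/\mathcal E' .
\end{equation*}

\begin{lemma}\label{deg}
$\chi(\mathcal R_C)\leq\deg\mathcal N_C$.
\end{lemma}

\begin{proof}
For sections $\theta_1,\theta_2,\theta_3$ of $\mathcal E$ near $c\in S$ we have
\begin{equation*}
\theta_1\wedge\theta_2\wedge\theta_3=\det\left(\frac{\theta_i(x)}{x},\ \theta_i(y),\ \theta_i(z)\right)\cdot x\,\partial_x\wedge\partial_y\wedge\partial_z .
\end{equation*}
The determinant is a ratio of two elements of $\bigwedge^3T_X\otimes k(C)$, so it lies in $k(C)$. It has positive order, so it vanishes at $c$. Hence $\det\mathcal E\subseteq\mathcal N_C(-S)$. By Lemma \ref{adm}ii), $\mathcal E'\supseteq T_{\tilde C}(-S)$. Therefore
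\begin{equation*}
\deg\mathcal R_C\leq\deg\mathcal N_C+2g(\tilde C)-2 ,
\end{equation*}
and we conclude by Riemann--Roch.
\end{proof}

By Lemma \ref{adm}i) there is a map $T_X\to n_*\mathcal R_C$. Its kernel is $T_X(-\log C)$ and its cokernel has finite support. It induces the \emph{obstruction map}
\begin{equation*}
\ob_C:H^1(X,T_X)\longrightarrow H^1(\tilde C,\mathcal R_C),
\end{equation*}
and the long exact sequences show that
\begin{equation}\label{onto}
H^2(T_X(-\log C))=0\quad\Longrightarrow\quad \ob_C\text{ is surjective}.
\end{equation}

The singularities of $X$ are infinitesimally rigid \cite{Sch}. So every $v\in\Der_{\C}(k)$ extends to derivations $v_i$ of $\cO_X$ on the members $U_i$ of an affine cover. The cocycle $\{v_i-v_j\}$ represents the Kodaira--Spencer class
\begin{equation*}
KS(v)\in H^1(X,T_X)=\Ext^1(\Omega_{X/k},\cO_X).
\end{equation*}

\begin{lemma}\label{kill}
$\ob_C(KS(v))=0$ for every $v\in\Der_{\C}(k)$.
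\end{lemma}

\begin{proof}
On the smooth affine curve $n^{-1}(U_i)$, extend $v$ to a derivation $w_i$ preserving the ideal of $S$. Such extensions exist locally and form a torsor under $T_{\tilde C}(-S)$, so one exists on all of $n^{-1}(U_i)$. Regard $v_i$ and $w_i$ as derivations $\cO_{X,C}\to k(C)$. Their difference $\theta_i=v_i-w_i$ is $k$-linear, so it is a section of $\mathcal E$ by Lemma \ref{adm}. Since $w_i-w_j$ is a section of $\mathcal E'$, the image of $v_i-v_j$ in $\mathcal R_C$ is the coboundary $\theta_i-\theta_j$.
\end{proof}

\section{Deformations of the pair}

We shall use the following results of Sano.

\begin{theorem}[Sano]\label{sano}
Let $X$ be a $\Q$-Fano threefold.

i) The deformations of $X$ are unobstructed \cite[Theorem 1.7]{S1}.

ii) $X$ has a deformation over a disk whose general fiber has only quotient singularities and $A_{1,2}/4$ points \cite[Theorem 1.1]{S2}.

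iii) If $D\in|-K_X|$ has only isolated singularities, then $(X,D)$ has a deformation over a disk whose general fiber is quasismooth \cite[Theorem 1.3]{S3}.
\end{theorem}

\begin{theorem}\label{main}
Let $X$ be a $\Q$-Fano threefold such that $|-K_X|$ is nonempty and has no fixed component, and let $D\in|-K_X|$. Then there is a deformation $(X_t,D_t)$ of $(X,D)$ over a disk, with $D_t\in|-K_{X_t}|$, such that $(X_t,D_t)$ is quasismooth for all $t\neq0$.
\end{theorem}

\begin{proof}
Let $\mathcal X\to T$ be the complete family of Lemma \ref{family}, with $X_0=X$. The base loci of the systems $|-K_{X_t}|$ are the fibers of a closed subset of $\mathcal X$. After shrinking $T$ around $0$, we may therefore assume that all these systems are mobile.

First we show that the open set $T^\circ\subseteq T$ over which the covering stacks are smooth is nonempty. By Theorem \ref{sano}ii), some fiber $X_t$ has only quotient singularities and $A_{1,2}/4$ points. By Proposition \ref{H2}, the map
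\begin{equation*}
\Ext^1(\Omega_{X_t},\cO_{X_t})\longrightarrow H^0\big(\mathcal{E}xt^1(\Omega_{X_t},\cO_{X_t})\big)
\end{equation*}
is surjective. The semiuniversal deformation of an $A_{1,2}/4$ point is the quotient by $\bmu_4$ of
\begin{equation*}
x^2+y^2+z^3+u^2+\alpha z=0 ,
\end{equation*}
and this hypersurface is smooth for $\alpha\neq0$. Since $T$ is smooth and the Kodaira--Spencer map at $t$ is surjective, there is an arc in $T$ through $t$ along which each of the parameters $\alpha$ has nonzero derivative. Its nearby points lie in $T^\circ$.

Next let $k$ be an algebraic closure of $\C(T)$, and let $X_k$ be the geometric generic fiber. It is a $\Q$-Fano threefold over $k$ with quotient singularities and mobile anticanonical system. Since $k$ is isomorphic to $\C$ as a field, Part \ref{part1} applies to it. The Kodaira--Spencer map is surjective at every closed point of $T$, so by generic base change
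\begin{equation*}
KS:\Der_{\C}(k)\longrightarrow H^1(X_k,T_{X_k})
\end{equation*}
is surjective. By Lemma \ref{kill},
\begin{equation}\label{zero}
\ob_C=0\qquad\text{for every irreducible curve }C\subseteq X_k .
\end{equation}

Suppose that $X_k$ has a multiple base curve, and choose $C$ as in Proposition \ref{first}. By Lemma \ref{deg}, $\chi(\mathcal R_C)\leq-1$, so
\begin{equation*}
H^1(\tilde C,\mathcal R_C)\neq0 .
\end{equation*}
By Proposition \ref{logC} and (\ref{onto}), $\ob_C$ is surjective. This contradicts (\ref{zero}).

So a general elephant of $X_k$ is smooth at the generic point of each base curve. By Bertini's theorem its singularities are isolated. Spreading out, we find a closed fiber $X_t$ having an elephant with isolated singularities.

Finally, the pairs $(X_t,D_t)$ with $D_t\in|-K_{X_t}|$ are parametrized by a projective bundle $\mathbb P\to T$, which is smooth and irreducible. Such a pair is quasismooth exactly when the covering stack of $X_t$ and the preimage of $D_t$ in it are both smooth. This is a Zariski open condition on $\mathbb P$. By the preceding paragraph, Theorem \ref{sano}iii) and the completeness of the family, it holds at some point of $\mathbb P$. So there is a disk in $\mathbb P$, centered at $(X,D)$, all of whose other points are quasismooth pairs.
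\end{proof}

\section{Picard number one}

Let $X$ be a $\Q$-factorial $\Q$-Fano threefold, and write the points $Q$ of its basket as $\frac1r(1,-1,b)$. Near each singular point, a Weil divisor $A$ is linearly equivalent to a multiple of $K=K_X$ \cite[Corollary 5.2]{Ka}. This defines integers $i=i_Q(A)\geq0$, which are additive in $A$ modulo $r$ and satisfy $i_Q(K)\equiv1$. Put
\begin{equation*}
e_Q(j)=\frac{\overline{bj}\,(r-\overline{bj})}{2r},
\end{equation*}
where the bar denotes the least nonnegative residue modulo $r$. Reid's formulas \cite[(10.2), (10.3)]{R2} read
\begin{align*}
\chi(A)&=1+\frac{A(A-K)(2A-K)+A\cdot c_2}{12}+\sum_Q\Big(-i\,\frac{r^2-1}{12r}+\sum_{j=0}^{i-1}e_Q(j)\Big),\\
24&=-K\cdot c_2+\sum_Q\frac{r^2-1}{r}.
\end{align*}
Define $\psi(A)=\chi(A)-\chi(K+A)$. Subtracting two instances of the first formula and using the second, we get
\begin{equation}\label{psi}
\psi(A)=2+\tfrac12(-K)\cdot A^2-\sum_Qe_Q(i_Q(A)).
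\end{equation}

\begin{lemma}\label{sub}
For Weil divisors $A_1$ and $A_2$,
\begin{equation*}
\psi(A_1+A_2)\geq\psi(A_1)+\psi(A_2)-2+(-K)\cdot A_1\cdot A_2 .
\end{equation*}
\end{lemma}

\begin{proof}
By (\ref{psi}) it is enough to show that $e_Q$ is subadditive. Let $l=\overline{bj}$ and $l'=\overline{bj'}$. Then $e_Q(j)+e_Q(j')-e_Q(j+j')$ equals $ll'/r$ if $l+l'<r$, and equals $(r-l)(r-l')/r$ otherwise.
\end{proof}

\begin{theorem}\label{prime}
Let $X$ be a Mori--Fano threefold with $|-K_X|\neq\emptyset$. Then the general member of $|-K_X|$ is reduced and irreducible.
\end{theorem}

\begin{proof}
Suppose that $-K\sim A_1+A_2$ with $A_1$ and $A_2$ effective and nonzero. Both are ample. By Kawamata--Viehweg vanishing,
\begin{equation*}
\psi(A_1)=h^0(A_1)-h^0(-A_2)=h^0(A_1).
\end{equation*}
In the same way $\psi(A_2)=h^0(A_2)$ and $\psi(-K)=h^0(-K)-1$. So Lemma \ref{sub} gives
\begin{equation*}
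\dim|-K|\geq\dim|A_1|+\dim|A_2|+(-K)\cdot A_1\cdot A_2>\dim|A_1|+\dim|A_2| .
\end{equation*}
The class group of $X$ is finitely generated. Hence the elephants which are reducible or non-reduced lie in a countable union of proper closed subsets of $|-K|$. They form a constructible set, so this set is not dense.
\end{proof}

\begin{corollary}\label{mori}
Let $X$ be a Mori--Fano threefold with $h^0(-K_X)\geq2$. Then $(X,D)$ deforms to a quasismooth pair for every elephant $D$. In particular $X$ deforms to a $\Q$-Fano threefold with only cyclic quotient singularities.
\end{corollary}

\begin{proof}
A linear system of positive dimension with a reduced irreducible member has no fixed component. So Theorem \ref{main} applies.
\end{proof}

\section{Numerical consequences}

\begin{corollary}\label{rank}
Let $X$ be a $\Q$-Fano threefold with mobile anticanonical system, for instance a Mori--Fano threefold of genus at least $0$. Then the indices $r_Q$ of the points of its basket satisfy
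\begin{equation*}
\sum\nolimits_Q(r_Q-1)\leq19 .
\end{equation*}
\end{corollary}

\begin{proof}
Let $(X_t,D_t)$ be quasismooth as in Theorem \ref{main}. The singular points of $X_t$ form the basket of $X$, and $D_t$ has a point of type $A_{r_Q-1}$ at each of them. We have $\omega_{D_t}\cong\cO_{D_t}$. Since $H^1(\cO_{X_t})=H^2(\cO_{X_t})=0$, the surface $D_t$ is connected and $H^1(\cO_{D_t})=0$. So its minimal resolution is a projective K3 surface. The exceptional curves span a negative definite sublattice of its Picard lattice, which is hyperbolic of rank at most $20$.
\end{proof}

For instance, genus $0$ and the basket $\{\frac1{23}(1,8,15)\}$ give $-K^3=14/23$ and $-K\cdot c_2=24/23$. These data satisfy the inequalities which define the list of \cite{BKR}. By Corollary \ref{rank}, no Mori--Fano threefold realizes them.

A $\Q$-Fano threefold is \emph{primary} if $K_X$ generates its class group modulo torsion. Building on \cite{T2}, Sano showed that a primary non-Gorenstein $\Q$-Fano threefold with a Du Val elephant has $h^0(-K_X)\leq10$ \cite[Corollary 1.10]{S1}.

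\begin{corollary}\label{takagi}
Every primary non-Gorenstein $\Q$-Fano threefold $X$ satisfies $h^0(-K_X)\leq10$.
\end{corollary}

\begin{proof}
A primary threefold is Mori--Fano, and we may assume $h^0(-K_X)\geq2$. In the proof of Theorem \ref{main}, take a smooth algebraic curve in $\mathbb P$ through a point $(X,D)$, whose general point is a quasismooth pair. The geometric generic fiber $X'$ over this curve has a Du Val elephant. It has the same basket and the same $h^0(-K)$ as $X$. By the result just quoted, it suffices to show that $X'$ is primary.

After a finite base change, a given Weil divisor on $X'$ extends to a Weil divisor $\mathcal A$ on the total space. Choose integers $l$ and $m>0$ such that $\mathcal A'=m(\mathcal A-lK)$ restricts to a principal divisor on the smooth locus of $X$. The nearby fibers have quotient singularities. So, for $m$ sufficiently divisible, $\mathcal A'$ is Cartier in a neighborhood of $X$, except possibly at the singular points of $X$. There $X$ has depth three, so $\mathcal A'$ is Cartier at these points too, by Grothendieck's local Lefschetz theorem (\cite[Exp.~XI]{SGA}, \cite[12.1.8]{KM}). The bundle $\cO(\mathcal A')$ is trivial on $X$ and $H^1(\cO_X)=0$, so it is trivial on $X'$.
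\end{proof}

\part{Appendices\label{part3}}

\section{Vanishing on orbifolds}

For varieties the following is a known form of the Akizuki--Nakano theorem (\cite{EV}, \cite{MO}, \cite{AMPW}). The use of root stacks in the proof follows \cite{MO}. The lemma applies to $\fW$ and to its smooth closed substacks, because a smooth separated stack with trivial generic stabilizer is the quotient of its frame bundle by a general linear group.

\begin{lemma}\label{AN}
Let $\mathfrak Y$ be a smooth proper Deligne--Mumford quotient stack of dimension $d$ with projective coarse space. Let $B=\sum B_i$ be a divisor with simple normal crossings, and let $N$ be a line bundle.

i) If $N+\sum\epsilon_iB_i$ is ample for some rational numbers $0\leq\epsilon_i<1$, then
\begin{equation*}
H^q\big(\mathfrak Y,\Omega^p_{\mathfrak Y}(\log B)\otimes N\big)=0\qquad\text{for }p+q>d .
\end{equation*}

ii) If $\Delta$ is a $\Q$-divisor supported on $B$ and $H=N-\Delta$ is ample, then $H^q(\mathfrak Y,K_{\mathfrak Y}+\lceil H\rceil)=0$ for $q>0$.
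\end{lemma}

\begin{proof}
i) Suppose first that $B=0$. By \cite[Theorem 1]{KV} there is a finite flat surjection $\pi:Y\to\mathfrak Y$ with $Y$ a smooth projective scheme. The trace makes $\Omega^p_{\mathfrak Y}$ a direct summand of $\pi_*\Omega^p_Y$. So the assertion follows from the Akizuki--Nakano theorem for $\pi^*N$.

Suppose next that all $\epsilon_i$ are zero. The weight filtration of $\Omega^p_{\mathfrak Y}(\log B)$ has graded pieces $\bigoplus_{|I|=l}\Omega^{p-l}_{B_I}$, where $B_I=\bigcap_{i\in I}B_i$ is smooth of dimension $d-l$. The first case applies to each $B_I$.

In general write $\epsilon_i=a_i/m$. Let $\sigma:\mathfrak Y'\to\mathfrak Y$ be the stack of $m$-th roots of the divisors $B_i$, so that $\sigma^*B_i=mB_i'$. It satisfies the hypotheses of the lemma, and $N'=\sigma^*N+\sum a_iB_i'$ is an ample line bundle on it. The functor $\sigma_*$ is exact, and
\begin{equation*}
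\Omega^p_{\mathfrak Y'}(\log B')=\sigma^*\Omega^p_{\mathfrak Y}(\log B),\qquad\sigma_*N'=N ,
\end{equation*}
the latter because $0\leq a_i<m$. So the second case gives the result.

ii) Let $B^+$ be the support of the fractional part of $\Delta$. Apply i) with $p=d$ to the divisor $B^+$ and the line bundle $\lceil H\rceil-B^+$.
\end{proof}

\section{Existence of a complete family}

\begin{lemma}\label{family}
Let $X$ be a $\Q$-Fano threefold. There is a flat projective family $\mathcal X\to T$ of $\Q$-Fano threefolds over a smooth irreducible variety, with $X_0=X$ for some $0\in T$, which has the following properties.

i) For every $t\in T$, each small deformation of $X_t$ is induced from the family, and the Kodaira--Spencer map $T_{T,t}\to\Ext^1(\Omega_{X_t},\cO_{X_t})$ is surjective.

ii) The covering stacks of the fibers form a flat proper family over $T$, and the spaces $H^0(X_t,-K_{X_t})$ are the fibers of a vector bundle on $T$.
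\end{lemma}

\begin{proof}
Embed $X$ by a very ample multiple of $-K_X$, and let $T$ be a neighborhood of $[X]$ in the Hilbert scheme. A small deformation of a terminal threefold singularity is again terminal, and it is the quotient of an equivariant deformation of the index-one cover (\cite[\S12]{KM}, \cite[\S2]{S1}). So, after shrinking $T$, all fibers are $\Q$-Fano and their covering stacks form a flat proper family. The relative dualizing sheaf of this family of stacks is invertible.

On each fiber, Kawamata--Viehweg vanishing gives $H^2(\cO)=H^1(\cO(1))=0$. So $\cO(1)$ and its sections extend over any deformation of the fiber. This says that the Hilbert scheme is smooth over the deformation functor of $X_t$, which proves i). By Theorem \ref{sano}i), $T$ is smooth, and we replace it by the component containing $[X]$. Finally $H^q(X_t,-K_{X_t})=0$ for $q>0$, and ii) follows by cohomology and base change.
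\end{proof}

\end{document}
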